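# Large deviations at speed N² for polynomials in Wigner and deterministic matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The trace of a smooth function of a polynomial in $N$-dimensional Wigner and deterministic matrices has fluctuations of order one. We determine the exponential rate of the probability that it deviates by a small multiple of $N$. The entries may be discrete, asymmetric and not identically distributed. The deterministic matrices need only be bounded in norm. The rate is a sum of two relative entropies, one from a spin system with a quadratic Hamiltonian and one from a Gaussian matrix model. In particular, deviations that preserve the mean and covariance of the entries have the same cost as for Gaussian matrices. In general the random matrices enter through a norm cutoff, which we remove for three classes of polynomials. The results follow from a general theorem on product measures: when the Hessian of a function is small and slowly varying, its free energy is given by matching first and second moments.

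## 1. Introduction

Free probability describes the typical spectrum of a polynomial in independent Wigner matrices and deterministic matrices [V]. The trace of such a polynomial has Gaussian fluctuations of order one [MMPS]. Bao and Munoz George [BM] made this central limit theorem quantitative. They bounded the cumulants of every order, for arbitrary bounded deterministic matrices, and deduced Cramér type asymptotics for deviations up to a small power of $N$. For one matrix, corrections to normality on mesoscopic scales were recently studied in [EK].

This line of questions ends at deviations of order $N$. There the limiting spectral distribution itself changes, the probability has the form $e^{-N^2I}$, and cumulants of all orders contribute to $I$.

For Gaussian matrices much is known on this scale. The rate was found for one matrix in [BG] and for an additive deformation in [GZ2]. For several matrices there are general bounds [BCG], and exact results for small or convex potentials [GM, GS, PS]. For bounded entries, concentration of measure [GZ1] gives the speed but not the rate. Augeri [A] records the problem as open even for one matrix of signs, and solves a sparse version. The results for heavier tails [BC] and for the largest eigenvalue [GH, CDG, GHR] concern slower speeds. We know of no published result giving the rate at speed $N^2$ for a polynomial in dense matrices with bounded entries.

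We compute this rate on an interval of deviations whose length does not depend on $N$. We allow several Wigner matrices and arbitrary bounded deterministic matrices. In this generality the model contains the Ising model (Example 1.7), so no closed formula can be expected. We show that such quadratic spin systems account for all of the non-Gaussian behavior.

The underlying theorem is not specific to matrices. The theory of nonlinear large deviations [CD, E2] justifies the naive mean-field approximation, which replaces a Hamiltonian by a linear one. Traces of matrix polynomials generally fall outside that theory, since their Hessians have full rank. We prove a second-order analogue, in which the Hamiltonian is replaced by a quadratic one and a Gaussian correction is added.

The formula itself is the *expectation consistent* approximation of Opper and Winther [OW], proposed as a heuristic for inference. Related formulas are proved for quadratic Hamiltonians with orthogonally invariant random couplings in [BS, FW]. Physicists have also predicted that a matrix of Ising spins at high temperature behaves like a spherical matrix model [CKPR, HMS]. Our contribution is a proof that the formula is asymptotically exact for a deterministic class of non-quadratic Hamiltonians.

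### 1.1. Preliminaries

We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm and $\|\cdot\|$ for the operator norm. For a measure $\rho$ and a function $\Phi$, put

$$\rho(\Phi)=\int\Phi\,d\rho,\qquad \rho^{\Phi}=\frac{e^{\Phi}\rho}{\rho(e^\Phi)}.$$

Relative entropy is denoted by $\mathrm{KL}$. A product measure $\nu=\bigotimes_i\nu_i$ on $\mathbb R^n$ is called *$v$-regular* if no $\nu_i$ is a point mass and

$$\operatorname{Var}\big(\nu_i^{\,hx-tx^2/2}\big)\le v\qquad\text{for all } i,\ h\in\mathbb R,\ t\ge0. \tag{1.1}$$

With $v=1$ this holds for laws supported in an interval of length 2, and for densities $e^{-W}$ with $W''\ge1$.

**Definition 1.1.** Let $\mathcal X=(X_1,\dots,X_d)$ be Hermitian matrices $X_k=N^{-1/2}(x^{(k)}_{ij})$. List the real and imaginary parts of the entries on and above the diagonal as a vector $x\in\mathbb R^n$. Diagonal entries and imaginary parts may vanish identically, in which case they are omitted, so that $n\asymp N^2$. We call $\mathcal X$ a *Wigner family* if the law $\nu$ of $x$ is a centered $1$-regular product measure. We write $\gamma_0$ for the centered Gaussian measure with the covariance of $\nu$.

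Rescaling reduces any fixed $v$ to $v=1$. Thus all uniformly bounded entries are covered.

Let $\mathcal D$ be a finite family of deterministic matrices of norm at most one. Let $P$ be a fixed polynomial such that $P(\mathcal X,\mathcal D)$ is Hermitian whenever the $X_k$ are. Fix a real $f\in C_c^\infty(\mathbb R)$. Fix also an odd $\chi\in C_c^\infty(\mathbb R)$ with $\chi(u)=u$ for $|u|\le R$, where $R$ is a large absolute constant. We study

$$\Theta=N\operatorname{Tr}f\big(P(\chi(\mathcal X),\mathcal D)\big). \tag{1.2}$$

With overwhelming probability $\chi(\mathcal X)=\mathcal X$. Since $P(\chi(\mathcal X),\mathcal D)$ is bounded, (1.2) includes the trace of the polynomial itself. Some cutoff is needed in that case, because the upper tail of $\operatorname{Tr}X^4$, for instance, is governed by a single large eigenvalue.

Throughout, $\delta$ is a small absolute constant, fixed in Section 3.

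**Definition 1.2.** Let $\gamma=\mathcal N(m,S)$ with $S>0$, and let $q(x)=\langle h,x\rangle+\frac12\langle x,Jx\rangle$ with $J$ symmetric and $\|J\|\le4\delta$. The pair $(\gamma,q)$ is *consistent* for $(\nu,F)$ if the three measures

$$\nu^q,\qquad \gamma^q,\qquad \gamma^F$$

are well defined and have the same mean and covariance. When this pair is unique, we set

$$\mathcal E(\nu,F)=\log\nu(e^q)+\log\gamma(e^F)-\log\gamma(e^q). \tag{1.3}$$

The first term in (1.3) is the free energy of a quadratic spin system. The second is a Gaussian integral, and the third is an explicit determinant formula.

### 1.2. Main results

In this subsection $N$ is large, and constants may depend on $d,P,f,\chi$. They do not depend on $N$, $\nu$ or $\mathcal D$.

**Theorem 1.3 (Free energy).** There is $\theta_0>0$ such that, for $|\theta|\le\theta_0$ and $F=\theta\Theta$, there is exactly one consistent pair $(\gamma,q)$, and

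$$\big|\log\mathbb E\,e^{\theta\Theta}-\mathcal E(\nu,\theta\Theta)\big|\le CN^{9/5}. \tag{1.4}$$

For any other statistic $\Theta'$ of the form (1.2),

$$|\nu^F(\Theta')-\gamma^F(\Theta')|\le C'N^{19/10}.$$

The second statement says that the tilted Wigner family has the noncommutative distribution of the Gaussian model $\gamma^F$. Now put

$$\Lambda_N(\theta)=N^{-2}\mathcal E(\nu,\theta\Theta),\qquad I_N(y)=\sup_{0\le\theta\le\theta_0}\{\theta y-\Lambda_N(\theta)\},\qquad y_0=N^{-2}\gamma_0(\Theta).$$

For tail estimates we need a condition that plays the role of the variance lower bound in [BM].

$(\mathbf C)$ The distance in $L^2(\gamma_0)$ from $\Theta/N$ to the polynomials of degree at most two in $x$ is at least a constant $\mathfrak c>0$.

For example, $\operatorname{Tr}\chi(X)^3$ satisfies $(\mathbf C)$ when the off-diagonal entries have unit variance.

**Theorem 1.4 (Large deviations).** Assume $(\mathbf C)$. There is $c>0$, depending also on $\mathfrak c$, such that uniformly for $y\in[y_0,y_0+c]$,

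$$\log\mathbb P(\Theta\ge N^2y)=-N^2I_N(y)+O(N^{19/10}),\qquad I_N(y)\ge c(y-y_0)^2. \tag{1.5}$$

Each such $y$ equals $\Lambda_N'(\theta)$ for some $\theta\in[0,\theta_0/2]$. For the consistent pair of $F=\theta\Theta$,

$$N^2I_N(y)=\mathrm{KL}(\nu^q\,\|\,\nu)+\mathrm{KL}(\gamma^F\,\|\,\gamma^q)+O(N^{19/10}). \tag{1.6}$$

Lower tails follow on replacing $f$ by $-f$. The first entropy in (1.6) is the cost of changing the mean and covariance of the entries. The second is the Gaussian cost of the remaining change. When the first vanishes, the rate is universal.

**Theorem 1.5 (Two moment theorem).** For $|\theta|\le\theta_0$ there is a quadratic polynomial $q_0$, depending on $\nu$ only through its covariance, with the following properties. Put $G=\theta\Theta-q_0$ and $\gamma_*=\gamma_0^G$. Then $\gamma_*$ has the mean and covariance of $\gamma_0$, and

$$\log\nu(e^G)=\log\gamma_0(e^G)+O(N^{9/5}).$$

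Let $\Theta_1,\dots,\Theta_p$ be statistics of the form (1.2), and let $C_1$ be a large constant. The event that $G,\Theta_1,\dots,\Theta_p$ all lie within $C_1N^{19/10}$ of their $\gamma_*$-means has $\nu$-probability

$$\exp\{-\mathrm{KL}(\gamma_*\,\|\,\gamma_0)+O(N^{19/10})\}.$$

**Theorem 1.6 (Removing the cutoff).** Let $\Theta^\circ=N\operatorname{Tr}f(P(\mathcal X,\mathcal D))$.

(i) If $P$ has degree one in $\mathcal X$, Theorems 1.3–1.5 hold with $\Theta=\Theta^\circ$.

(ii) Suppose the entries are symmetric and every monomial of $P$ has even degree in $\mathcal X$. Then (1.4), and (1.5) under $(\mathbf C)$, hold with $\Theta^\circ$ in place of $\Theta$ in the expectation and in the probability.

(iii) The conclusion of (ii) also holds for every $P$ without deterministic matrices, if each $X_k$ is real with zero diagonal and identically distributed off-diagonal entries.

(iv) In case (iii), suppose the entry laws are symmetric and independent of $N$. Then $\Lambda_N$ converges uniformly on $[-\theta_0,\theta_0]$. Hence, under $(\mathbf C)$, the limit of $N^{-2}\log\mathbb P(\Theta^\circ\ge N^2y)$ exists for all $y$ in an open interval with left endpoint $\lim y_0$.

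In case (iv) the consistent pair has $m=h=0$, $S=\Sigma\otimes I$ and $J=\lambda\otimes I$, for $d\times d$ matrices $\Sigma$ and $\lambda$. Writing $w=(x^{(1)}_{12},\dots,x^{(d)}_{12})$, formula (1.3) becomes

$$\mathcal E=\log\mathcal N(0,\Sigma\otimes I)(e^{\theta\Theta})+\binom N2\Big[\log\mathbb E\,e^{\langle w,\lambda w\rangle/2}+\tfrac12\log\det(I-\Sigma\lambda)\Big].$$

With deterministic matrices the spin system need not decouple.

**Example 1.7.** Index the rows by $(\mathbb Z/L)^2$ with $L$ odd, and let $D_1,D_2$ be the two shifts. Let $X$ have zero diagonal and independent signs as entries. For each pair $\pm a\ne0$, the variables $x_{i,i+a}$ form a spin configuration on the torus. The statistic

$$N\operatorname{Tr}(XD_1XD_1^*+XD_2XD_2^*)$$

is twice the total nearest-neighbor interaction of these configurations. Its exponential moment is the partition function of $(N-1)/2$ independent two-dimensional Ising models.

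We turn to the general theorem. For symmetric tensors $T$ and $Q$ of orders three and four, square brackets denote contraction with a vector $a$ or a matrix $B$. With suprema over $|a|=|b|=|B|=1$, set

$$\|T\|_{1|2}=\sup|T[a]|=\sup|T[B]|,\qquad \|T\|_{1|1|1}=\sup\|T[a]\|,$$

$$\|Q\|_{2|2}=\sup|Q[B]|,\qquad \|Q\|_{1|1|2}=\sup|Q[a\otimes b]|.$$

These are the partition norms of [La, AW]. Call a function *tame* if it is smooth and each of its derivatives of order at least two is bounded. For tame $F$ and $0<\varepsilon\le1$, let $\|F\|_\varepsilon$ be the supremum over $x$ of

$$\max\Big\{\frac{|\nabla F(0)|}{\sqrt n},\ \|\nabla^2F\|,\ \|\nabla^3F\|_{1|2},\ \|\nabla^4F\|_{2|2},\ \frac{\|\nabla^3F\|_{1|1|1}}{\varepsilon},\ \frac{\|\nabla^4F\|_{1|1|2}}{\varepsilon}\Big\}.$$

**Theorem 1.8.** Let $\nu$ be a centered $1$-regular product probability measure on $\mathbb R^n$, and let $\|F\|_\varepsilon\le\delta$. There is exactly one consistent pair, and

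$$\big|\log\nu(e^F)-\mathcal E(\nu,F)\big|\le Cn\,\varepsilon^{2/5}$$

with an absolute constant $C$.

**Remark 1.9.** These results hold at small coupling and do not give a full large deviation principle. At strong coupling, simulations of matrices of signs show glassy or ordered phases in which the Gaussian description fails [CKPR, HMS]. We do not claim that the error exponents are optimal.

### 1.3. Proof strategy

We tilt $\nu$ by $\langle y,x\rangle-t|x|^2/2$, as in Eldan's stochastic localization [E1]. The true free energy solves a viscous Hamilton–Jacobi equation in $(t,y)$. After a slight smoothing of $\nu$, it agrees with $\mathcal E$ for large $t$, because the measure is then nearly a point mass. So it suffices to show that $\mathcal E$ nearly solves the same equation. This amounts to showing that the response of the consistent mean to $y$ has nearly the same trace as the consistent covariance.

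We compute the discrepancy exactly. Each of its terms pairs a derivative tensor of the Gaussian model with one of the spin system. The Polchinski flow (see [BBD]) shows that the former are small on products of unit vectors. It also shows that the third derivative of the spin system is an average of sums of only $n$ such products, with a similar structure at fourth order. The pairing is therefore $O(n\varepsilon)$. The use of a small injective norm to detect Gaussian behavior is in the spirit of the second order Poincaré inequality [Ch].

### 1.4. Organization

Section 2 proves the tensor estimates. Section 3 constructs the consistent pair. Section 4 proves Theorem 1.8. Section 5 treats matrices and proves Theorems 1.3–1.6.

## 2. Tensor estimates under Gaussian convolution

In Sections 2–4, $C$ denotes an absolute constant that does not depend on $\delta\le1/64$. The letter $\zeta$ denotes a standard Gaussian vector. Unless stated otherwise, $\|F\|_\varepsilon\le\delta$, and $\nu$ is a finite $v$-regular product measure with $v\le2$, not necessarily centered or normalized.

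### 2.1. The flow

For a matrix $M$ and a tensor $T$, write $M^*T=T(M\cdot,\dots,M\cdot)$. This multiplies each of our norms by at most $\|M\|^k$, where $k$ is the order of $T$. For $S\ge0$, define $T\star_ST$ as the sum of

$$\langle T[a\otimes b],\,S\,T[c\otimes d]\rangle$$

over the three pairings of $a,b,c,d$.

**Lemma 2.1.** We have

$$\|T\star_ST\|_{2|2}\le3\|S\|\,\|T\|_{1|2}^2,\qquad \|T\star_ST\|_{1|1|2}\le3\|S\|\,\|T\|_{1|2}\|T\|_{1|1|1}.$$

*Proof.* One pairing acts on matrices as $B\mapsto T[S\,T[B]]$, and both bounds are immediate for it. The other two act as $B\mapsto\sum_kT_kBT_k$, up to transposition, where $T_k=T[S^{1/2}e_k]$. By Cauchy–Schwarz this map has norm at most

$$\Big\|\sum_kT_k^2\Big\|=\sup_{|a|=1}|S^{1/2}T[a]|^2\le\|S\|\,\|T\|_{1|2}^2 .$$

It sends $a\otimes b$ to $T[a]\,S\,T[b]$, whose Hilbert–Schmidt norm is at most $\|S\|\,\|T[a]\|\,|T[b]|$. ∎

**Lemma 2.2.** Let $\Phi$ be tame with $\|\nabla^2\Phi\|\le\alpha$. Let $S\ge0$ satisfy $\alpha\|S\|\le1/4$, and put

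$$u_s(z)=\log\mathbb E\,e^{\Phi(z+\sqrt s\,S^{1/2}\zeta)},\qquad 0\le s\le1.$$

Then $\|\nabla^2u_s\|\le2\alpha$. For a standard Brownian motion $\beta$, let $Z_0=z$, $M_0=I$ and

$$dZ_r=S\nabla u_{1-r}(Z_r)\,dr+S^{1/2}d\beta_r,\qquad \dot M_r=S\nabla^2u_{1-r}(Z_r)M_r .$$

Then $\|M_r^{\pm1}\|\le2$, the law of $Z_1$ is $\mathcal N(z,S)^\Phi$, and

$$\nabla^3u_1(z)=\mathbb E\,M_1^*\nabla^3\Phi(Z_1), \tag{2.1}$$

$$\nabla^4u_1(z)=\mathbb E\,M_1^*\nabla^4\Phi(Z_1)+\int_0^1\mathbb E\,M_r^*\big(\nabla^3u_{1-r}\star_S\nabla^3u_{1-r}\big)(Z_r)\,dr. \tag{2.2}$$

*Proof.* Under the tilted law of $\zeta$, the potential has Hessian at least $\frac34I$. The matrix $\nabla^2u_s$ is the mean of $\nabla^2\Phi$ plus the covariance of $\nabla\Phi$. The Brascamp–Lieb inequality bounds its norm by $\alpha+\frac43\alpha^2\|S\|\le2\alpha$. Hence $\|M_r^{\pm1}\|\le e^{1/2}$.

The higher derivatives of $u_s$ are sums of joint cumulants of derivatives of $\Phi$, which are Lipschitz functions. They are therefore bounded, with bounds that may depend on $n$.

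The function $e^{u_s}$ solves the heat equation, and $Z$ is the corresponding Doob transform of $z+S^{1/2}\beta$. This gives the law of $Z_1$.

Put $H=\nabla^2u_s$, $T=\nabla^3u_s$, $Q=\nabla^4u_s$ and $\mathcal L=\frac12\langle S,\nabla^2\rangle+\langle S\nabla u_s,\nabla\rangle$. Differentiating the equation

$$\partial_su_s=\tfrac12\langle S,\nabla^2u_s+\nabla u_s\otimes\nabla u_s\rangle$$

three and four times gives

$$(\partial_s-\mathcal L)T=\sum T(\dots,SH\cdot,\dots),\qquad (\partial_s-\mathcal L)Q=\sum Q(\dots,SH\cdot,\dots)+T\star_ST .$$

Each sum runs over the slots of the tensor. Apply Itô's formula to $M_r^*\nabla^ku_{1-r}(Z_r)$ for $k=3,4$. The derivative of $M_r$ cancels these sums, and the local martingales are bounded. Taking expectations gives (2.1) and (2.2). ∎

Replacing $S$ by $sS$ gives the same formulas for $u_s$.

### 2.2. The Gaussian model and the spin system

With $q$ as in Definition 1.2, put

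$$U(m,S)=\log\mathcal N(m,S)(e^F),\qquad V(h,J)=\log\nu(e^q).$$

Let $U_k$ and $V_k$ be the $k$-th derivatives in the first argument. From now on $0<S\le8I$ and $\|J\|\le4\delta$.

**Lemma 2.3.** We have

$$\|U_2\|\le2\|F\|_\varepsilon,\qquad \|U_3\|_{1|2}+\|U_4\|_{2|2}\le C\delta,\qquad \|U_3\|_{1|1|1}+\|U_4\|_{1|1|2}\le C\varepsilon,$$

$$0<V_2\le2vI,\qquad \|V_3\|_{1|2}+\|V_4\|_{2|2}\le C.$$

*Proof.* The bounds on $U$ follow from Lemmas 2.1 and 2.2 with $\Phi=F$.

For $V$, put $J_+=J+4\delta I$, so that $0\le J_+\le8\delta I$, and

$$\Phi_\nu(h)=\sum_i\log\int e^{h_ix-2\delta x^2}\,\nu_i(dx).$$

The Hubbard–Stratonovich identity gives $V(h,J)=\log\mathbb E\,e^{\Phi_\nu(h+J_+^{1/2}\zeta)}$.

By (1.1), each summand of $\Phi_\nu$ has second derivative at most $v$ everywhere. So all the tilted one-dimensional laws are sub-Gaussian with variance proxy $v$, and their cumulants of order $k\ge2$ are bounded by a constant depending only on $k$. Thus $\Phi_\nu$ is tame, and its derivative tensors are diagonal with bounded entries. Lemmas 2.1 and 2.2 apply with $\alpha=v$.

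Finally, $V_2$ is the covariance of $\nu^q$. It is positive definite because no $\nu_i$ is a point mass. ∎

The next lemma is where we use the independence of the coordinates.

**Lemma 2.4.** Let $B_1,\dots,B_n$ be symmetric matrices, and put $B(a,b)=(\langle a,B_jb\rangle)_{j\le n}$. Suppose that $|B(a,b)|\le\varepsilon|a||b|$ for all $a,b$. Then, for any matrix $K$ and any symmetric matrices $B'_j$ with $|B_j'|\le1$,

$$\Big|\sum_j\langle V_3[Ke_j],B_j\rangle\Big|\le Cn\varepsilon\|K\|,\qquad \Big|\sum_j\langle V_4[B_j'],B_j\rangle\Big|\le Cn\varepsilon .$$

*Proof.* Call a family $(a_i)_{i\le n}$ *bounded* if the matrix with columns $a_i$ has norm at most $C$. By (2.1), $V_3$ is an average of tensors

$$\sum_{i\le n}\tau_ia_i^{\otimes3},\qquad |\tau_i|\le C,\quad (a_i)\text{ bounded}. \tag{2.3}$$

For such a tensor the first sum equals $\sum_i\tau_i\langle K^{\top}a_i,B(a_i,a_i)\rangle$. This proves the first bound.

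For the second bound use (2.2). Represent each of the two third derivatives in the integral as an average of tensors (2.3). The second sum becomes an average of boundedly many expressions of the forms

$$\sum_i\tau_i\langle B(a_i,a_i),B'(a_i,a_i)\rangle,$$

$$\sum_{i,j}\Omega_{ij}\langle B(a_i,a_i),B'(b_j,b_j)\rangle,\qquad \sum_{i,j}\Omega_{ij}\langle B(a_i,b_j),B'(a_i,b_j)\rangle .$$

Here $(a_i)$ and $(b_j)$ are bounded families and $|\tau_i|\le C$. The entries of $\Omega$ have the form $\tau_i'\tau_j''\langle a_i',J_+a_j''\rangle$, with bounded coefficients and bounded families. Hence $\|\Omega\|\le C$ and $|\Omega|\le C\sqrt n$.

For any two bounded families,

$$|B(a_i,b_j)|\le C\varepsilon,\qquad \sum_{i,j}|B'(a_i,b_j)|^2\le C\sum_k|B_k'|^2\le Cn.$$

By Cauchy–Schwarz, the first two expressions are at most $C\cdot\varepsilon\sqrt n\cdot\sqrt n$ in absolute value. The third is at most $C\varepsilon\,|\Omega|\sqrt n$. ∎

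## 3. The consistent pair

### 3.1. A fixed point equation

Consider the convex sets

$$\mathcal A_1=\{(g,J):g\in\mathbb R^n,\ \|J\|\le4\delta\},\qquad \mathcal A_2=\{(\xi,S):\xi\in\mathbb R^n,\ 0<S\le8I\},$$

with the norm $|g|+|J|$, respectively $|\xi|+|S|$. Define $\mathcal U(\xi,S)=(g,J)$ and $\mathcal V(g,J)=(\xi,S)$ by

$$\mathcal U:\qquad g=U_1(\xi-Sg,S),\qquad J=U_2(I+SU_2)^{-1},$$

$$\mathcal V:\qquad \xi=V_1(g-J\xi,J),\qquad S=V_2(I+JV_2)^{-1}.$$

In each line the second derivative is evaluated at the same point as the first. By Lemma 2.3, the implicit equations are contractions with constant at most $16\delta$. For small $\delta$, the map $\mathcal U$ sends $\mathcal A_2$ into $\mathcal A_1$ with $\|J\|\le3\|F\|_\varepsilon$, and $\mathcal V$ sends $\mathcal A_1$ into $\mathcal A_2$.

**Lemma 3.1.** Put $A=I-SJ$. The differential of $\mathcal U$ is given by

$$dg=J\,d\xi+\tfrac12A^{\top}U_3[dS],\qquad dJ=A^{\top}\big(U_3[l]+\tfrac12U_4[dS]\big)A,\qquad l=d\xi-S\,dg. \tag{3.1}$$

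The differential of $\mathcal V$ is given by

$$d\xi=S\,dg+\tfrac12A\,V_3[dJ],\qquad dS=A\big(V_3[k]+\tfrac12V_4[dJ]\big)A^{\top},\qquad k=dg-J\,d\xi. \tag{3.2}$$

Consequently $\mathcal U$ is $C\delta$-Lipschitz and $\mathcal V$ is $C$-Lipschitz.

*Proof.* The heat equation reads $\partial_SU[dS]=\frac12\langle dS,U_2+U_1\otimes U_1\rangle$. Differentiate it once and twice in $m$. For $m=\xi-Sg$ we have $dm+dS\,g=l$, so

$$dg=U_2l+\tfrac12U_3[dS],\qquad dU_2=U_3[l]+\tfrac12U_4[dS]+U_2\,dS\,U_2 .$$

Also $(I+SU_2)^{-1}=A$ and $dJ=A^{\top}(dU_2-U_2\,dS\,U_2)A$. This gives (3.1).

The function $V$ satisfies the same heat equation in $(h,J)$. Exchanging the roles of the variables gives (3.2). The Lipschitz bounds follow from Lemma 2.3. ∎

We fix $\delta$ so small that both compositions of $\mathcal U$ and $\mathcal V$ are $\frac12$-Lipschitz, and so that the absolute smallness requirements below hold.

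**Proposition 3.2.** There is exactly one consistent pair. It is a stationary point of the right side of (1.3), viewed as a function of $(m,S,h,J)$.

*Proof.* The map $\mathcal U\circ\mathcal V$ has a unique fixed point $(g,J)$ in the complete space $\mathcal A_1$. Let $(\xi,S)=\mathcal V(g,J)$, and put $m=\xi-Sg$ and $h=g-J\xi$. Then $\gamma^q$ has mean $\xi$ and covariance

$$\Gamma=(S^{-1}-J)^{-1}.$$

The measure $\nu^q$ has mean $V_1$ and covariance $V_2$. The equations defining $\mathcal V$ say exactly that these equal $\xi$ and $\Gamma$.

The measure $\gamma^F$ has mean $m+SU_1$ and covariance $S+SU_2S$. The equations defining $\mathcal U$ say exactly that these also equal $\xi$ and $\Gamma$.

Conversely, take a consistent pair with common mean $\xi$, and put $g=h+J\xi$. Then $S=(V_2^{-1}+J)^{-1}\le8I$, and the same identities give a fixed point.

The derivatives of (1.3) in $(h,J)$ are differences of the first two moments of $\nu^q$ and $\gamma^q$. The derivatives in $(m,S)$ are differences of the expectations of a quadratic polynomial under $\gamma^F$ and $\gamma^q$. All of them vanish. ∎

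We keep the notation $\xi,\Gamma,g$ of this proof. The fixed point is interior. By the implicit function theorem, it depends smoothly on any parameter on which $U$ and $V$ depend smoothly. By stationarity, **we may hold the pair fixed when taking one derivative of $\mathcal E$.**

We also record that

$$g=\gamma^F(\nabla F)=\gamma^F(\nabla q). \tag{3.3}$$

### 3.2. A priori bounds

**Lemma 3.3.** We have $|\log\nu(e^F)-\mathcal E(\nu,F)|\le Cnv$.

*Proof.* With $G=F-q$, the difference equals $\log\nu^q(e^G)-\log\gamma^q(e^G)$. We have $\|\nabla^2G\|\le5\delta$. By (3.3), $\gamma^F(\nabla G)=0$. So $b=\nabla G(\xi)$ satisfies

$$|b|^2\le25\delta^2\operatorname{Tr}\Gamma\le Cnv.$$

Let $\rho$ be $\nu^q$ or $\gamma^q$. Since $V_2\le2vI$ for every $h$, in both cases

$$\rho(e^{\langle a,x-\xi\rangle})\le e^{v|a|^2}\qquad\text{for all }a.$$

Jensen's inequality gives $\log\rho(e^G)\ge G(\xi)-Cnv$. In the other direction,

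$$\rho(e^{G-G(\xi)})\le\rho\big(e^{\langle b,x-\xi\rangle+5\delta|x-\xi|^2/2}\big)\le\mathbb E\,e^{v|b+\sqrt{5\delta}\,\zeta|^2}\le e^{Cnv}.$$

Thus both logarithms are within $Cnv$ of $G(\xi)$. ∎

**Lemma 3.4.** Suppose that $\nu$ is a centered probability measure.

(a) The quantities $\nu^F(|x|^2)$, $\nu^q(|x|^2)$ and $|h|^2$ are at most $Cn$.

(b) Let $\|\Theta\|_\varepsilon\le1$ and $F_s=F+s\Theta$. On any interval where $\|F_s\|_\varepsilon\le\delta$,

$$\frac d{ds}\mathcal E(\nu,F_s)=\gamma_s^{F_s}(\Theta),\qquad \Big|\frac{d^2}{ds^2}\mathcal E(\nu,F_s)\Big|\le Cn,$$

where $\gamma_s$ is the Gaussian measure in the consistent pair for $F_s$.

*Proof.* (a) Sub-Gaussianity gives $\nu(e^{|x|^2/8})\le2^{n/2}$. By the entropy inequality and Jensen's inequality,

$$\tfrac18\nu^\Phi(|x|^2)\le n+\mathrm{KL}(\nu^\Phi\|\nu)\le n+\nu^\Phi(\Phi)-\nu(\Phi).$$

For $\Phi=F$, use $|F(x)-F(0)|\le\delta(n+|x|^2)$ and absorb the quadratic term on the left.

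For $\Phi=q$, put $\sigma^2=\nu^q(|x|^2)=\gamma^F(|x|^2)$. By (3.3), $|h|\le\delta\sqrt n+5\delta\sigma$. The right side is then at most $n+C\delta(n+\sigma^2)$, and we absorb again.

(b) The first formula follows from stationarity. For the second, let $\phi(m,S,s)=\partial_sU=\mathcal N(m,S)^{F_s}(\Theta)$. We claim that, at the consistent pair,

$$|\nabla_m\phi|+|\nabla_m^2\phi|\le C\sqrt n,\qquad |\partial_s\phi|\le Cn. \tag{3.4}$$

By (a), $\gamma_s^{F_s}(|\nabla\Theta|^2)\le Cn$. Since $\partial_s\phi$ is the variance of $\Theta$, the Brascamp–Lieb inequality gives the last bound.

Next apply Lemma 2.2 with $\Phi=F_s$, and write $\phi_r=\partial_su_r$. Then $(\partial_r-\mathcal L)\phi_r=0$ and $\phi_0=\Theta$. Differentiating this equation and using Itô's formula as before shows that $M_r^{\top}\nabla\phi_{1-r}(Z_r)$ is a martingale, and that

$$\nabla^2\phi_1=\mathbb E\,M_1^{\top}\nabla^2\Theta(Z_1)M_1+\int_0^1\mathbb E\,M_r^{\top}\big(\nabla^3u_{1-r}[S\nabla\phi_{1-r}]\big)(Z_r)M_r\,dr.$$

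The integrands have at most linear growth in $Z$, which justifies taking expectations. The martingale property gives

$$\mathbb E|\nabla\phi_{1-r}(Z_r)|\le4\,\mathbb E|\nabla\Theta(Z_1)|\le C\sqrt n.$$

Together with $|\nabla^2\Theta|\le\sqrt n$ and Lemma 2.3, this proves (3.4).

At fixed input $(\xi,S)$, the $s$-derivative of $\mathcal U$ is

$$dg=A^{\top}\nabla_m\phi,\qquad dJ=A^{\top}\big(\nabla_m^2\phi-U_3[S\,dg]\big)A.$$

It has norm $O(\sqrt n)$. By contraction, so does the $s$-derivative of the fixed point $(\xi,S,g,J)$. The heat equation now shows that the total derivative of $\phi$ is

$$\partial_s\phi+\langle\nabla_m\phi,\dot\xi-S\dot g\rangle+\tfrac12\langle\nabla_m^2\phi,\dot S\rangle=O(n).\qquad∎$$

## 4. Linear response and the free energy

### 4.1. The response of the mean

**Proposition 4.1.** Let $\xi(y)$ and $\Gamma(y)$ be the consistent mean and covariance for $(e^{\langle y,x\rangle}\nu,F)$. Then $\xi$ is $C$-Lipschitz, and

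$$|\operatorname{div}\xi-\operatorname{Tr}\Gamma|\le Cn\varepsilon.$$

*Proof.* The tilt replaces $\mathcal V(g,J)$ by $\mathcal V(g+y,J)$. By contraction,

$$|d\xi|+|dS|+|dg|+|dJ|\le C|dy|. \tag{4.1}$$

In (3.2) we must replace $dg$ by $dg+dy$. In particular $k=K\,dy$ for a matrix $K$ with $\|K\|\le C$.

Insert the first equation of (3.1) into the first equation of (3.2). This gives

$$A\,d\xi=S\,dy+\tfrac12SA^{\top}U_3[dS]+\tfrac12AV_3[dJ].$$

Since $A^{-1}S=\Gamma$ and $SA^{\top}=AS$,

$$d\xi=\Gamma\,dy+\tfrac12S\,U_3[dS]+\tfrac12V_3[dJ].$$

Take the trace, and write $\partial_j=\partial/\partial y_j$ and $B_j=A^{\top}U_3[Se_j]A$. Substituting $\partial_jS$ from (3.2), we obtain

$$2(\operatorname{div}\xi-\operatorname{Tr}\Gamma)=\sum_j\langle V_3[Ke_j],B_j\rangle+\frac12\sum_j\langle V_4[\partial_jJ],B_j\rangle+\sum_j\langle V_3[e_j],\partial_jJ\rangle .$$

By Lemma 2.3, $|B(a,b)|\le C\varepsilon|a||b|$. By (4.1), $|\partial_jJ|\le C$. So Lemma 2.4 bounds the first two sums by $Cn\varepsilon$.

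For unit vectors $a,b$, equations (3.1) and (4.1) give

$$|\langle a,dJ\,b\rangle|\le C\big(\|U_3\|_{1|1|1}|l|+\|U_4\|_{1|1|2}|dS|\big)\le C\varepsilon|dy|.$$

Thus the family $(\partial_jJ)_j$ also satisfies the hypothesis of Lemma 2.4, with $C\varepsilon$ in place of $\varepsilon$. This bounds the third sum. ∎

### 4.2. Proof of Theorem 1.8

Existence and uniqueness were proved in Proposition 3.2. Put $\eta=\varepsilon^{2/5}$ and $t_*=\eta^{-3/2}$.

*Step 1: smoothing.* For $0\le r\le\eta$, let $\nu_r=\nu*\mathcal N(0,rI)$. Write one coordinate as $x=x'+\sqrt r\,\zeta$, and tilt it by $hx-tx^2/2$. Then $x'$ has its original law tilted by $(hx'-tx'^2/2)/(1+rt)$. Given $x'$, the variable $x$ is Gaussian with mean $(x'+rh)/(1+rt)$ and variance $r/(1+rt)$. Hence the tilted variance is at most

$$\frac r{1+rt}+\frac1{(1+rt)^2}. \tag{4.2}$$

In particular $\nu_r$ is $2$-regular. By the heat equation and stationarity,

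$$\partial_r\log\nu_r(e^F)=\tfrac12\nu_r^F(\Delta F+|\nabla F|^2),\qquad \partial_r\mathcal E(\nu_r,F)=\tfrac12\nu_r^q(\Delta q+|\nabla q|^2).$$

Both are $O(n)$ by Lemma 3.4(a). So replacing $\nu$ by $\nu_\eta$ changes each side of the theorem by $O(n\eta)$.

*Step 2: localization.* Put

$$\nu_{t,y}=e^{\langle y,x\rangle-t|x|^2/2}\nu_\eta,\qquad w(t,y)=\log\nu_{t,y}(e^F),\qquad \hat w(t,y)=\mathcal E(\nu_{t,y},F).$$

Direct differentiation gives

$$\partial_tw+\tfrac12\Delta w+\tfrac12|\nabla w|^2=0.$$

Stationarity gives

$$\nabla\hat w=\xi,\qquad \partial_t\hat w+\tfrac12\operatorname{Tr}\Gamma+\tfrac12|\xi|^2=0.$$

Therefore $\varrho=e^{w-\hat w}$ solves

$$\partial_t\varrho+\tfrac12\Delta\varrho+\langle\xi,\nabla\varrho\rangle+\tfrac12(\operatorname{div}\xi-\operatorname{Tr}\Gamma)\varrho=0.$$

By Lemma 3.3, $\varrho$ is bounded. By Proposition 4.1, the drift is Lipschitz in $y$ and the potential is $O(n\varepsilon)$. The Feynman–Kac formula yields

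$$|(w-\hat w)(0,0)|\le\sup_y|(w-\hat w)(t_*,y)|+Cn\varepsilon t_* .$$

By (4.2), $\nu_{t_*,y}$ is $v$-regular with

$$v=t_*^{-1}+(\eta t_*)^{-2}\le2\eta.$$

So Lemma 3.3 bounds the supremum by $Cn\eta$. Since $\varepsilon t_*=\eta$, the theorem follows. ∎

**Corollary 4.2.** In the setting of Theorem 1.8, let $\|F\|_\varepsilon\le\delta/2$ and $\|\Theta\|_\varepsilon\le1$. Then

$$|\nu^F(\Theta)-\gamma^F(\Theta)|\le Cn\varepsilon^{1/5},\qquad \nu^F\big(|\Theta-\gamma^F(\Theta)|\ge Cn\varepsilon^{1/5}\big)\le2e^{-n\varepsilon^{2/5}}.$$

*Proof.* Theorem 1.8 and Lemma 3.4(b) give, for $|s|\le\delta/2$,

$$\log\nu^F\big(e^{s(\Theta-\gamma^F(\Theta))}\big)\le Cn(s^2+\varepsilon^{2/5}).$$

Take $s=\pm\delta\varepsilon^{1/5}/2$ and apply Jensen's and Markov's inequalities. ∎

## 5. Traces of polynomials and quantitative laws

From now on $\varepsilon=N^{-1/2}$, and constants are as in Section 1.2. Note that $n\varepsilon^{2/5}\asymp N^{9/5}$ and $n\varepsilon^{1/5}\asymp N^{19/10}$.

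### 5.1. The norms of a trace

**Lemma 5.1.** The statistic (1.2) is tame and $\|\Theta\|_\varepsilon\le C$. The same holds for $\Theta^\circ$ when $P$ has degree one in $\mathcal X$.

*Proof.* Call a matrix-valued function of $\mathcal X$ *admissible* if it has the following property for every $k\ge1$. At each point, its $k$-th derivative is an integral of maps

$$(a_1,\dots,a_k)\mapsto A_0\,a_{\sigma(1)}^{(i_1)}A_1\cdots a_{\sigma(k)}^{(i_k)}A_k,\qquad \|A_j\|\le1,$$

against a measure of total variation at most $C_k$. Here $\sigma$ is a permutation, and $a^{(i)}$ is the component of the direction $a$ along $X_i$.

Polynomials of degree one in $\mathcal X$ are admissible. So are sums and products of bounded admissible functions. If $Y$ is Hermitian and admissible, iterate Duhamel's formula

$$de^{itY}=it\int_0^1e^{istY}\,dY\,e^{i(1-s)tY}\,ds .$$

It shows that $e^{itY}$ is admissible with constants $O((1+|t|)^k)$. By Fourier inversion, $\varphi(Y)$ is admissible for $\varphi\in C_c^\infty$. Thus the matrix functions in the lemma are admissible.

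It follows that $\nabla^k\Theta$ is such an integral of tensors

$$N^{1-k/2}\operatorname{Tr}(b_1\cdots b_k).$$

Each $b_j$ is the image of one direction under a linear map from $\mathbb R^n$ to matrices, of norm at most $\sqrt2$ for the Hilbert–Schmidt norm. In particular $\Theta$ is tame.

Fix a partition of the $k$ slots, and test against one tensor of unit Hilbert–Schmidt norm on each block. Each of the $k$ summation indices in the trace joins two cyclically adjacent slots. If they lie in the same block, the summation is a partial trace, which increases the Hilbert–Schmidt norm by at most $\sqrt N$. The remaining indices join different blocks. Contracting the blocks two at a time, Cauchy–Schwarz bounds the result by the product of their norms.

The partition norm is therefore at most $CN^{1-k/2+r/2}$, where $r$ counts the indices of the first kind. The cases we need are:

| norm | $k$ | largest $r$ | bound |
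|---|---|---|---|
| gradient | 1 | 1 | $CN$ |
| Hessian, operator norm | 2 | 0 | $C$ |
| blocks of sizes 1, 2 | 3 | 1 | $C$ |
| blocks of sizes 1, 1, 1 | 3 | 0 | $CN^{-1/2}$ |
| blocks of sizes 2, 2 | 4 | 2 | $C$ |
| blocks of sizes 1, 1, 2 | 4 | 1 | $CN^{-1/2}$ |

Since $\sqrt n\asymp N$, the lemma follows. ∎

### 5.2. Proofs of the main results

*Proof of Theorem 1.3.* For small $\theta_0$, Lemma 5.1 gives $\|\theta\Theta\|_\varepsilon\le\delta/2$. Apply Theorem 1.8 and Corollary 4.2. ∎

*Proof of Theorem 1.5.* Let $\Gamma_0\le I$ be the covariance of $\gamma_0$, and let $F=\theta\Theta$. In Section 3.1, replace $\mathcal V$ by

$$(g,J)\mapsto\big(0,(\Gamma_0^{-1}+J)^{-1}\big).$$

This map also sends $\mathcal A_1$ into $\mathcal A_2$ and is $C$-Lipschitz. Its composition with $\mathcal U$ therefore has a fixed point.

As in Proposition 3.2, we obtain $(\gamma,q_0)$ such that $\gamma^{q_0}=\gamma_0$, and such that $\gamma^F=\gamma_0^G$ has mean zero and covariance $\Gamma_0$. The quadratic part of $q_0$ has norm at most $C|\theta|$. By (3.3), its linear part has norm at most $C|\theta|\sqrt n$. So $\|G\|_\varepsilon\le C|\theta|\le\delta/2$, after decreasing $\theta_0$.

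By construction, $(\gamma_0,0)$ is the consistent pair for $(\nu,G)$. Thus $\mathcal E(\nu,G)=\log\gamma_0(e^G)$, and Theorem 1.8 gives the first claim.

By Corollary 4.2, the event $E$ in the theorem has $\nu^G(E)\ge1/2$. Therefore

$$\log\nu(E)=\log\nu(e^G)+\log\nu^G(e^{-G}\mathbf 1_E)=\log\gamma_0(e^G)-\gamma_*(G)+O(N^{19/10}).$$

The main term equals $-\mathrm{KL}(\gamma_*\|\gamma_0)$. ∎

*Proof of Theorem 1.4.* For $F=0$ the consistent pair is $(\gamma_0,0)$. By Lemma 3.4(b),

$$\Lambda_N(0)=0,\qquad \Lambda_N'(0)=y_0,\qquad |\Lambda_N''|\le C. \tag{5.1}$$

This gives $I_N(y)\ge c(y-y_0)^2$ for $y$ in a fixed right neighborhood of $y_0$.

*Step 1: the range of $\Lambda_N'$.* Take $\theta=\theta_0/2$, and let $G$ and $q_0$ be as above. View $G$ as a function of the standard Gaussian vector $\zeta=\Gamma_0^{-1/2}x$. Its Hessian has norm at most $C\theta\le1/2$. By the Gaussian Poincaré inequality and $(\mathbf C)$,

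$$\mathbb E|\nabla G|^2\ge\operatorname{Var}G\ge\mathfrak c^2\theta^2N^2.$$

For $0<s<1$, the law of $\zeta+s\nabla G(\zeta)$ has relative entropy

$$\tfrac{s^2}2\mathbb E|\nabla G|^2+\mathbb E\big[s\Delta G-\log\det(I+s\nabla^2G)\big]\le\tfrac{s^2}2\mathbb E|\nabla G|^2+Cs^2\theta^2n$$

with respect to the law of $\zeta$. The Gibbs variational principle and Taylor's formula give

$$\log\gamma_0(e^G)-\gamma_0(G)\ge(s-s^2)\,\mathbb E|\nabla G|^2-Cs^2\theta^2n\ge c\theta^2N^2$$

for a suitable constant $s$.

Next use Jensen's inequality, Theorem 1.5, and Corollary 4.2 for the statistic $q_0$. Since $\gamma_*(q_0)=\gamma_0(q_0)$,

$$\log\nu(e^{\theta\Theta})\ge\log\nu(e^G)+\nu^G(q_0)\ge\theta\gamma_0(\Theta)+c\theta^2N^2-CN^{19/10}.$$

By (1.4) and the mean value theorem, $\Lambda_N'([0,\theta_0/2])$ contains $[y_0,y_0+2c]$, for a new constant $c>0$.

*Step 2: the tail.* Markov's inequality and (1.4) give, for every $y$,

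$$\log\mathbb P(\Theta\ge N^2y)\le-N^2I_N(y)+CN^{9/5}. \tag{5.2}$$

Let $0\le\theta\le\theta_0/2$ and $y'=\Lambda_N'(\theta)$. Apply (1.4) at $\theta$ and at $\theta\pm N^{-1/10}$, and use (5.1). Markov's inequality shows that, under $\nu^{\theta\Theta}$,

$$|\Theta-N^2y'|\le C_2N^{19/10}$$

with probability at least $1/2$. Undoing the tilt,

$$\log\mathbb P\big(\Theta\ge N^2y'-C_2N^{19/10}\big)\ge-N^2\big(\theta y'-\Lambda_N(\theta)\big)-CN^{19/10}. \tag{5.3}$$

By Step 1 we may choose $y'=y+C_2N^{-1/10}$. Since $\theta y'-\Lambda_N(\theta)\le I_N(y')$ and $I_N$ is $\theta_0$-Lipschitz, (5.2) and (5.3) prove (1.5).

They also show that $I_N(y')=\theta y'-\Lambda_N(\theta)+O(N^{-1/10})$ whenever $y'=\Lambda_N'(\theta)$ with $0\le\theta\le\theta_0/2$. Finally, $\gamma^F(q)=\nu^q(q)$, so

$$N^2\big(\theta\Lambda_N'-\Lambda_N\big)=\big[\nu^q(q)-\log\nu(e^q)\big]+\big[\gamma^F(F-q)-\log\gamma^q(e^{F-q})\big].$$

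The two brackets are the entropies in (1.6). ∎

*Proof of Theorem 1.6.* Part (i) follows from Lemma 5.1, since the preceding proofs use only the bound on $\|\Theta\|_\varepsilon$.

*Parts (ii) and (iii).* Choose a smooth even $\varphi$ with $\mathbf 1_{|u|>R}\le\varphi\le\mathbf 1_{|u|>R-1}$. The rank of $P(\mathcal X,\mathcal D)-P(\chi(\mathcal X),\mathcal D)$ is at most $C\sum_k\operatorname{Tr}\varphi(X_k)$. By eigenvalue interlacing,

$$|\Theta^\circ-\Theta|\le\Xi:=C_3N\sum_k\operatorname{Tr}\varphi(X_k).$$

Since $1-\varphi\in C_c^\infty$, Lemma 5.1 gives $\|\Xi\|_\varepsilon\le C$. The quantity $\log\mathbb E\,e^{\theta\Theta^\circ}$ lies between the two quantities $\log\mathbb E\,e^{\theta\Theta\pm|\theta|\Xi}$. Decrease $\theta_0$ if necessary. By Theorem 1.8 and Lemma 3.4(b), (1.4) for $\Theta^\circ$ will follow from

$$\gamma^F(\Xi)\le CN\qquad\text{for }F=\theta\Theta+s\Xi,\quad |s|\le|\theta|. \tag{5.4}$$

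The potential of $\gamma^F$ has Hessian at least $(\frac18-\delta)I$. Its centered linear functionals are therefore sub-Gaussian with an absolute constant. Let $\bar X_k=\gamma^F(X_k)$. A net argument on the unit sphere gives

$$\|X_k-\bar X_k\|\le R-2$$

with $\gamma^F$-probability at least $1-e^{-N}$, if the absolute constant $R$ is large enough.

By uniqueness, the consistent pair is invariant under every orthogonal map that preserves both $\nu$ and $F$. In case (ii), the map $x\mapsto-x$ gives $\bar X_k=0$. In case (iii), permutations give

$$\bar X_k=b_kN^{-1/2}(\mathbf 1\mathbf 1^{\top}-I),$$

and $|b_k|\le C$ by Lemma 3.4(a). In either case, on the event above, $X_k$ has at most one eigenvalue outside $[-R+1,R-1]$. This proves (5.4).

Step 2 of the proof of Theorem 1.4 used only (1.4) and the properties of $\Lambda_N$. So it applies to $\Theta^\circ$.

*Part (iv).* Invariance under conjugation by signed permutations forces $\xi=g=0$, $S=\Sigma\otimes I$ and $J=\lambda\otimes I$. On such pairs, $\mathcal V$ is a map $\lambda\mapsto\Sigma$ that does not depend on $N$. We claim that, whenever $\Sigma_N\to\Sigma>0$ with $\Sigma_N\le8I$, the expectations of

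$$N^{-2}\Theta\qquad\text{and}\qquad N^{-1}\operatorname{Tr}X_kX_l$$

under $\rho_N=\mathcal N(0,\Sigma_N\otimes I)^{\theta\Theta}$ converge.

We use the Langevin argument of [GS]. The measure $\rho_N$ is centered, and the Hessian of its potential lies between two positive constants. By [Da, Theorem 1], the Euler scheme for its Langevin dynamics, started at zero, is within

$$C(e^{-c\tau p}+\sqrt\tau)\sqrt n$$

of $\rho_N$ in the quadratic Wasserstein distance after $p$ steps of small size $\tau$.

The noise in the scheme consists of independent GOE matrices with their diagonals removed. The drift is Lipschitz in Hilbert–Schmidt norm. It is a linear term plus the off-diagonal part of the gradient of $\theta\operatorname{Tr}f(P(\chi(\mathcal X)))$, up to a constant factor. By the Fourier and Duhamel formulas of Lemma 5.1, this gradient is uniformly approximable on operator norm balls by polynomials whose coefficients do not depend on $N$.

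A fixed polynomial in GOE matrices has bounded norm with overwhelming probability. By orthogonal invariance and the Gaussian Poincaré inequality, its diagonal is within $o(\sqrt N)$ of a scalar matrix in mean square Hilbert–Schmidt norm. The scalar converges by asymptotic freeness.

By induction on $p$, each iterate can therefore be approximated by fixed polynomials in the GOE matrices, to within any fixed multiple of $\sqrt N$ in that norm. Asymptotic freeness [V] gives convergence of the two statistics for these polynomials. Letting the approximation errors tend to zero proves the claim.

The claim shows that the maps $\mathcal U:\Sigma\mapsto\lambda$ converge pointwise, since $\lambda$ is $\Sigma^{-1}$ minus the inverse of the $d\times d$ covariance matrix of one entry. The compositions $\mathcal U\circ\mathcal V$ are uniform contractions, so their fixed points converge.

Applying the claim once more, $\Lambda_N'(\theta)=N^{-2}\gamma^{\theta\Theta}(\Theta)$ converges for each $\theta$. By (5.1), $\Lambda_N$ converges uniformly. Hence $I_N$ converges, and the last assertion follows from part (iii). ∎
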